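\documentclass[a4paper,reqno,12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Num}{Num}
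\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Geometrically infinite automorphism groups]
{Doubly degenerate and purely loxodromic automorphism groups of algebraic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We realize doubly degenerate Kleinian groups as automorphism groups of rational surfaces and of blow-ups of K3 and Enriques surfaces; for all other projective surfaces, geometrical finiteness holds.
We also construct a rational surface whose automorphism group is finitely generated and purely loxodromic, but not convex cocompact.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Geometrical finiteness for automorphism groups}

The automorphism group of a smooth complex projective surface $X$ acts on a hyperbolic space $\HH_X\subset\Num(X)\otimes\RR$, and its image $\Aut(X)^*$ is a Kleinian group.
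The entropy of an automorphism is its translation length.
Following Totaro's work on the cone conjecture (see \cite{Tot}), Kikuta \cite{Kik} proved that $\Aut(X)^*$ is geometrically finite for K3, Enriques and Coble surfaces, and Takatsu \cite{Tak} independently did so for K3 surfaces.
This is what gives access to the methods of geometric group theory.
In particular, the gap theorem for entropy norms of Kikuta--Takada--Takatsu \cite{KTT} uses two of its consequences: relative hyperbolicity, and the finiteness of the number of conjugacy classes of positive and bounded entropy.

One therefore wants to know how far geometrical finiteness extends.
It fails when the group is not finitely generated.
After Lesieutre's example in dimension six \cite{Les}, such groups were found on blow-ups of K3 surfaces \cite{DO}, on blow-ups of Enriques surfaces \cite{KO,DGLOWY}, and recently on a rational surface \cite{DOYZ}.
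The theory of Kleinian groups has a subtler source of geometrical infiniteness.
If a hyperbolic $3$-manifold of finite volume fibers over the circle, then the fundamental group of the fiber is a free group or a surface group whose limit set is the whole $2$-sphere.
Such a group is \emph{doubly degenerate}.
To our knowledge, it was not known whether this can happen for the automorphism group of a surface.

\subsection{Main results}

\subsubsection{Doubly degenerate groups}

We call a Kleinian group of $\HH^3$ a \emph{virtual fiber group} if it is commensurable with the fundamental group of the fiber of a finite-volume hyperbolic $3$-manifold fibering over the circle.

\begin{athm}[Proposition \ref{prop:others}, Theorems \ref{thm:K3} and \ref{thm:rat3}]\label{thm:A}
\leavevmode
\begin{enumerate}
\item Let $X$ be a smooth complex projective surface such that $\Aut(X)^*$ is geometrically infinite. Then $X$ is rational, or a non-minimal surface birational to a K3 surface, or a non-minimal surface birational to an Enriques surface.
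\item Each of these three classes contains a surface $X$ such that $\Aut(X)$ is finitely generated, virtually free and geometrically infinite.
More precisely, $\Aut(X)$ preserves a totally geodesic $\HH^3\subset\HH_X$, on which it acts with finite kernel as a virtual fiber group.
\end{enumerate}
\end{athm}

Part (i) follows quickly from known results, and the content lies in (ii).
The examples are a K3 surface blown up at twelve points, an Enriques surface blown up at six points, and a rational surface of Picard number $13$.
In the last case $\Aut(X)$ is a free group of finite rank, and it has infinitely many conjugacy classes with the same positive entropy (Corollary \ref{cor:entropy}).

\subsubsection{Purely loxodromic groups}

A geometrically finite group without parabolic elements is convex cocompact.
Thus, for a K3 surface, the only obstruction to convex cocompactness is a genus-one fibration of positive Mordell--Weil rank \cite{Kik}.
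For mapping class groups, Farb--Mosher \cite{FM} raised the question of whether finitely generated purely pseudo-Anosov subgroups are convex cocompact.
The corresponding question for surfaces has a negative answer, even for full automorphism groups.

\begin{athm}[Theorem \ref{thm:rat4}]\label{thm:B}
There is a smooth complex projective rational surface $X$ of Picard number $13$ with the following properties.
\begin{enumerate}
\item $\Aut(X)$ is finitely generated.
\item Every automorphism of $X$ other than the identity has positive entropy.
\item The limit set of $\Aut(X)$ is a round $3$-sphere, and $\Aut(X)$ is not convex cocompact.
\end{enumerate}
\end{athm}

\subsubsection{A wall-crossing formula}

Let $Y$ be the blow-up of $\PP^2$ at ten smooth points of a nodal cubic $D$.
Restriction to $D$ gives the \emph{period} $\varphi\colon K_Y^\perp\to\Pic^0(D)\cong\CC^*$.
An automorphism $g$ fixing $D$ pointwise acts on the first-order neighborhood of $D$ by a shear, which is measured by a number $c(g)\in\CC$.
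The rational examples rest on the following formula for this number.

\begin{athm}[Theorem \ref{thm:formula}]\label{thm:C}
Suppose that $\varphi(\alpha)\neq1$ for every root $\alpha\in K_Y^\perp$. Then, for any $x$ in the positive cone of $K_Y^\perp$,
\[
c(g)=\frac12\sum_{\alpha\in K_Y^\perp,\ \alpha^2=-2}\bigl(\sgn(\alpha\cdot x)-\sgn(\alpha\cdot g_*x)\bigr)\varphi(\alpha).
\]
\end{athm}

Thus $c$ is a weighted count of the hyperplanes crossed by a geodesic, like the cohomology classes constructed by Millson \cite{Mil}.

The proofs of Theorems \ref{thm:A} and \ref{thm:B} have three ingredients.
\begin{itemize}
\item A hyperbolic lattice $\Gamma$ acts on a surface and acts on an invariant rational curve by translations $c\colon\Gamma\to\CC$.
Blowing up points cuts the automorphism group down to $\ker c$.
Cutting down a group in this way is the idea of \cite{Les,DO}.
Jets along a fixed curve, and the family of blow-ups with moving center, are also used in \cite{DOYZ}.
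In those papers the aim is to destroy finite generation, whereas we have to keep it.
\item We compute $c$ exactly, in \S\ref{ss:action} and \S\ref{ss:formula}.
\item We prove that $\ker c$ is finitely generated by pushing paths upward in a graph whose vertices are cusps.
This is in the spirit of Bestvina--Brady Morse theory \cite{BB} and of its applications to hyperbolic manifolds \cite{JNW,BM,IMM}.
Here the required paths are supplied by involutions which reverse $c$.
\end{itemize}

\subsection{Organization of the paper}

Section \ref{sec:prelim} fixes terminology and proves Theorem \ref{thm:A}(i).
Section \ref{sec:fg} contains the criterion for finite generation.
Section \ref{sec:K3} treats K3 and Enriques surfaces.
Section \ref{sec:rat} treats rational surfaces and proves Theorems \ref{thm:B} and \ref{thm:C}.

\section{Preliminaries}\label{sec:prelim}

We work over $\CC$. A \emph{root} of a lattice is a vector of square $-2$.

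\subsection{Kleinian groups}

A Kleinian group is \emph{geometrically finite} if it is finitely generated and some $\epsilon$-neighborhood of its convex core has finite volume \cite{Bow}.
Otherwise it is \emph{geometrically infinite}.
These properties depend only on the commensurability class.
Elementary groups and convex cocompact groups are geometrically finite.

\begin{lem}\label{lem:infinite}
Let $G$ be a Kleinian group of $\HH^n$ preserving a totally geodesic subspace $H$ of dimension at least $2$.
Suppose that its image in the isometry group of $H$ is commensurable with an infinite normal subgroup of infinite index in a lattice.
Then the limit set of $G$ is $\partial H$, and $G$ is geometrically infinite.
\end{lem}
\begin{proof}
An infinite normal subgroup of a non-elementary Kleinian group has the same limit set as the group.
So the convex core of $G$ is $H/G$, which has infinite volume, and so do its $\epsilon$-neighborhoods.
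\end{proof}

For a finitely generated group $\Gamma$, let $\Sigma^1(\Gamma)$ be the set of nonzero homomorphisms $\chi\colon\Gamma\to\RR$ such that $\{\chi\ge0\}$ spans a connected subgraph of the Cayley graph.
It does not depend on the finite generating set.

\begin{thm}[{\cite[Theorem B1]{BNS}}]\label{thm:BNS}
Let $N$ be a normal subgroup of $\Gamma$ with abelian quotient.
Then $N$ is finitely generated if and only if $\Sigma^1(\Gamma)$ contains every nonzero $\chi$ that vanishes on $N$.
\end{thm}

We also use Stallings' fibration theorem \cite{Sta} in the following form.
If $\Gamma$ is a non-uniform lattice of $\HH^3$ and $\Gamma\to\ZZ$ is a nonzero homomorphism with finitely generated kernel, then this kernel is a virtual fiber group.
It is virtually free, since the fiber has punctures.

\subsection{Surfaces with geometrically finite automorphism group}

\begin{prop}\label{prop:others}
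Let $X$ be a smooth projective surface which is neither rational nor a non-minimal surface birational to a K3 or Enriques surface.
Then $\Aut(X)^*$ is geometrically finite.
\end{prop}
\begin{proof}
We may assume that $\Aut(X)^*$ is non-elementary, so that it contains a loxodromic element.
By \cite{Can}, $X$ is then a K3 surface, an Enriques surface, or an iterated blow-up of an abelian surface $A$.
The first two cases are in \cite[Theorem A]{Kik}.
By \cite[Theorem 2.1]{Kaw}, $\Aut(A)$ has a rational polyhedral fundamental domain on the rational hull of the positive cone, so it acts on $\HH_A$ with finite covolume.
This settles the case $X=A$.

If $X\ne A$, a subgroup $G\subset\Aut(X)$ of finite index fixes all centers of the blow-ups.
Take one of them as the origin of $A$, so that $G\subset\mathrm{GL}(T_0A)$.
No center is infinitely near, for otherwise $G$ would fix a tangent direction and be solvable.
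If $g\in G$ is loxodromic, then $g-1$ is an isogeny, so all centers are torsion points.
Hence $G$ has finite index in $\Aut(A,0)$, and it acts with finite covolume on $\HH_A\subset\HH_X$.
\end{proof}

\section{A criterion for finite generation}\label{sec:fg}

\subsection{Two complexes of cusps}

For $r\in\{4,5\}$, let $M_r$ be the lattice with basis $F_1,\dots,F_r$ and
\[
F_a^2=0,\qquad F_a\cdot F_b=2\quad(a\ne b).
\]
It has signature $(1,r-1)$. All its squares are divisible by $4$, so it has no roots.
Let $W_r$ be the group generated by the permutations of the basis and by the isometry $\eta$ which fixes $F_1,F_2,F_3$ and sends $F_d$ to $F_1+F_2+F_3-F_d$ for $d\ge4$.
Let $\K_r$ be the simplicial complex whose maximal simplices are the $W_r$-translates of $\{F_1,\dots,F_r\}$.
We have $\K_4\subset\K_5$.
A \emph{sheet} of $\K_r$ is a $W_r$-translate of $\K_4$.

To an edge $\gamma=\{F,F'\}$ we attach the involution
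\begin{equation}\label{eq:iota}
\iota_\gamma(x)=-x+(x\cdot F')F+(x\cdot F)F'.
\end{equation}
It fixes $F$ and $F'$, and is $-1$ on their orthogonal complement.

\begin{lem}\label{lem:W}
\leavevmode
\begin{enumerate}
\item $W_r$ is a lattice of $\HH^{r-1}$ containing every $\iota_\gamma$. Its parabolic fixed points are the vertices of $\K_r$.
\item $\K_4$ is the tessellation of $\HH^3$ by regular ideal tetrahedra, with six tetrahedra around each edge.
If $abcd$ and $abce$ are adjacent tetrahedra, then
\begin{equation}\label{eq:rec}
\iota_{ae}=\iota_{ab}\,\iota_{ad}\,\iota_{ac}.
\end{equation}
\item The group $\widetilde\Gamma\subset W_4$ generated by the six involutions of one tetrahedron contains every $\iota_\gamma$, and has finite index in $W_4$.
\end{enumerate}
\end{lem}
\begin{proof}
The group $W_r$ is generated by the reflections in the vectors $F_a-F_{a+1}$ together with the reflection in $F_1+F_2+F_3-2F_4$ if $r=4$, or in $F_1+F_2+F_3-F_4-F_5$ if $r=5$.
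The Coxeter diagram is the chain $A_{r-1}$ with one more node attached to its third node, by an edge labelled $6$ or $4$ respectively.
These are the simplex groups $[3,3,6]$ and $[4,3^{2,1}]$.
In each case the simplex has finite volume and exactly one ideal vertex, namely $F_1$ (see \cite[\S6.9]{Hum}).
The first group is the symmetry group of the tessellation in (ii).

For $r=4$, the involution attached to $\{F_1,F_2\}$ is $((34)\eta)^3$.
For $r=5$, it is the product of the reflections in the three mutually orthogonal vectors $F_1+F_2+F_c-F_d-F_e$, where $\{c,d,e\}=\{3,4,5\}$.
This proves (i).

Put $a=\infty$ in the upper half-space. Then $e=b+c-d$, and $\iota_{ab}$ acts on $\CC$ by $z\mapsto 2b-z$. This gives \eqref{eq:rec}.
Consequently $\widetilde\Gamma$ contains every $\iota_\gamma$ and is normal in $W_4$.
The group $W_4/\widetilde\Gamma$ is a quotient of the finite group $[3,3,3]$.
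\end{proof}

\subsection{Height functions}

\begin{dfn}
A \emph{height function} on $\K_r$ is a real function $\beta$ on the set of edges such that
\begin{equation}\label{eq:height}
\beta(\iota_\gamma\gamma')=2\beta(\gamma)-\beta(\gamma')
\end{equation}
for all edges $\gamma,\gamma'$.
A sheet is \emph{generic} if in each of its tetrahedra the six edges have distinct heights.
A tetrahedron is \emph{generic} if the sheet containing it is generic.
\end{dfn}

\begin{lem}\label{lem:forms}
There is a finite set $\F$ of nonzero linear forms on $\RR^6$, all vanishing on constant vectors, with the following property.
For any height function, a tetrahedron with ordered vertices is generic as soon as no member of $\F$ vanishes on its six heights.
\end{lem}
\begin{proof}
By \eqref{eq:rec} and \eqref{eq:height}, we have $\beta(ae)=\beta(ab)-\beta(ad)+\beta(ac)$.
So the heights of any tetrahedron in the sheet are obtained from those of the given one by an invertible linear map, which fixes constant vectors and does not depend on $\beta$.
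Each difference of two heights in a tetrahedron is therefore a nonzero linear form of the stated kind.
Finitely many tetrahedra suffice, because $\widetilde\Gamma$ preserves these differences up to sign and has finitely many orbits.
\end{proof}

\begin{prop}\label{prop:Sigma}
Let $\Gamma\subset W_r$ be a subgroup of finite index and $\chi\colon\Gamma\to\RR$ a homomorphism.
Let $\beta$ be a height function with $\beta(g\gamma)=\beta(\gamma)+\chi(g)$ for all $g\in\Gamma$.
If every maximal simplex of $\K_r$ contains a generic tetrahedron, then $\chi\ne0$ and $\pm\chi\in\Sigma^1(\Gamma)$.
\end{prop}
\begin{proof}
It suffices to treat $\chi$, since $-\beta$ satisfies the same hypotheses.
Let $\G$ be the $\Gamma$-invariant graph formed by the edges of the generic tetrahedra.
Any two maximal simplices are linked by a chain in which consecutive members share a triangle.
A tetrahedron in a maximal simplex contains at least two vertices of each of its triangles.
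Hence $\G$ is connected.

We claim that the endpoints of each edge $ab$ of $\G$ are joined by a path in $\G$ whose edges are all higher than $ab$.
Take a generic sheet containing $ab$, and let $x_i$ $(i\in\ZZ/6)$ be the vertices around $ab$ in this sheet, in cyclic order.
Put
\[
u_i=\beta(ax_i)-\beta(ab),\quad v_i=\beta(bx_i)-\beta(ab),\quad m_i=\beta(x_ix_{i+1})-\beta(ab).
\]
These numbers are nonzero. Since $\iota_{ab}x_i=x_{i+3}$, they change sign under $i\mapsto i+3$.
If $u_iv_i>0$ for some $i$, then one of the paths $a,x_i,b$ and $a,x_{i+3},b$ works.
Otherwise $u_iv_i<0$ for all $i$.
Choose $i$ with $u_iu_{i+1}<0$.
After replacing $i$ by $i+3$ if necessary, we have $m_i>0$.
One of $x_i,x_{i+1}$ has $u>0$ and the other has $v>0$, which gives a path of length three. This proves the claim.

The gain in height is bounded below, as $\Gamma$ has finitely many orbits of tetrahedra.
By iteration, any two vertices of $\G$ are joined by a path all of whose edges are as high as we please.
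In particular $\chi\neq0$.

It remains to pass to the Cayley graph.
Let $\gamma_1,\dots,\gamma_m$ represent the $\Gamma$-orbits of edges of $\G$.
For each $F$ in a set of representatives of the orbits of vertices, fix a free abelian subgroup $A_F$ of finite index in the stabilizer of $F$.
Edge stabilizers are finite, so the set of $g\in\Gamma$ such that some $g\gamma_i$ contains $F$ is a finite union of cosets $A_Fu$.
Choose a finite generating set containing these elements $u$ and bases of the groups $A_F$.

If $g\gamma_i$ and $g'\gamma_j$ share a vertex, then $g'=gu^{-1}au'$ with $a\in A_F$ for some $F$.
Write $a$ as a word in the basis, placing the letters with $\chi\ge0$ first.
This gives a path from $g$ to $g'$ on which $\chi\ge\min\{\chi(g),\chi(g')\}-C$, for a constant $C$.

Now let $\chi(g)\ge0$.
Joining $\gamma_1$ to $g\gamma_1$ by edges of height at least $\beta(\gamma_1)$, we obtain a path from $1$ to $g$ inside $\{\chi\geq-C'\}$, where $C'$ is independent of $g$.
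Choose a generator $t$ and $k>0$ with $k\chi(t)> C'$.
Apply the above to $t^{-k}gt^k$ and translate by $t^k$.
This joins $t^k$ to $gt^k$, and hence $1$ to $g$, inside $\{\chi\ge0\}$.
\end{proof}

The next lemma will provide generic tetrahedra when $r=5$.

\begin{lem}\label{lem:five}
Let $f_1,\dots,f_5$ be nonzero real functions on the ten edges of a $4$-simplex, each with sum zero.
If $f_i$ vanishes on the edges through the $i$-th vertex for every $i$, then their span has dimension at least $3$.
\end{lem}
\begin{proof}
Suppose that the span $\Lambda$ has dimension at most $2$.
If $f_i$ and $f_j$ are not proportional, they span $\Lambda$, so all of $\Lambda$ vanishes on the edge $ij$.
No three of the $f_i$ are proportional, since a nonzero function of sum zero is not supported on a single edge.
Hence $\Lambda$ is supported on at most two edges, and $\dim\Lambda=1$.
Then all five functions are proportional, a contradiction.
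\end{proof}

\section{K3 surfaces and Enriques surfaces}\label{sec:K3}

We use complete intersections of two divisors of degree $(1,1,1,1)$ in $(\PP^1)^4$.
Their four projections span a copy of $M_4$; see \cite{HO} for K3 surfaces of Picard number four whose automorphism groups are congruence subgroups of Bianchi groups.
Our surfaces have in addition two singular points of type $E_6$.

\subsection{The equations}

The parameters are $p=(p_1,\dots,p_4)$ with $p_1=1$, and $s$.
In this section, \emph{general} refers to a nonempty Zariski open set of parameters, and $\{a,b,c,d\}=\{1,2,3,4\}$.
Put
\[
P(t)=\prod_a(t-p_a),\qquad \pi_a=P'(p_a),\qquad \kappa=-\frac{sP(0)^2}{P(s)},\qquad \ell_k=\sum_a\frac{p_a^k}{\pi_a}w_a,
\]
where $w_1,\dots,w_4$ are affine coordinates on $(\PP^1)^4$. We have
\[
Q\coloneqq\ell_0^2-\ell_1\ell_{-1}=\sum_{a<b}g_{ab}w_aw_b,\qquad g_{ab}=-\frac{(p_a-p_b)^2}{p_ap_b\pi_a\pi_b}.
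\]
Define
\[
C=\sum_d\frac{p_d}{\pi_d(p_d-s)}\prod_{a\neq d}w_a,\qquad
Q'=\kappa\sum_{a<b}g_{cd}(p_a-s)(p_b-s)w_aw_b .
\]
Let $V\subset(\PP^1)^4$ be the intersection of the divisors of degree $(1,1,1,1)$ given by
\[
G=Q+C,\qquad H=\ell_1+Q'.
\]
For $s\ne0$, consider the involution
\[
\varepsilon\colon w_a\mapsto\lambda_a/w_a,\qquad \lambda_a=\frac1{\kappa(p_a-s)}.
\]
Comparing coefficients gives $w_1w_2w_3w_4\cdot\varepsilon^*G=\kappa\lambda_1\lambda_2\lambda_3\lambda_4H$. So $\varepsilon$ preserves $V$.

Write $\one=(1,1,1,1)$ and $\theta=(1/p_1,\dots,1/p_4)$.
The identities
\[
\sum_a\frac{p_a^k}{\pi_a}=0\quad(k=0,1,2),\qquad \sum_a\frac1{p_a\pi_a}=-\frac1{P(0)}
\]
show that $\one,p,\theta$ form a basis of $\ker\ell_1$, with $\ell_0(\one)=\ell_0(p)=0$ and $\ell_0(\theta)=-1/P(0)$.
Complete this basis by a vector of $\ker\ell_0$.
We obtain local coordinates $x,y,z$ on the smooth germ $\{H=0\}$ at the origin, such that $\ell_0=-x/P(0)$ and
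\begin{equation}\label{eq:w}
w_a=z+p_ay+\theta_ax+(\text{terms of order}\ge2).
\end{equation}

\begin{lem}\label{lem:E6}
For general parameters, $\varepsilon$ has no fixed point on $V$, and $V$ has a singularity of type $E_6$ at the origin.
More precisely, if $x,y,z$ have weights $6,4,3$, then the part of lowest weight of its local equation is
\begin{equation}\label{eq:E6}
A(x-\alpha_+z^2)(x-\alpha_-z^2)+By^3,\qquad AB\ne0,\quad \alpha_+\neq\alpha_-.
\end{equation}
\end{lem}
\begin{proof}
On $\{H=0\}$ we have $G=\ell_0^2+\Phi$, where $\Phi=C+\ell_{-1}Q'$ is a cubic form.
We evaluate $\Phi$ at $w=p-p_d\one$.
There $C=-p_d/(p_d-s)$ and $\ell_{-1}=p_d/P(0)$.
Moreover, by Lagrange interpolation of $1/t$ at the three points $p_a$ with $a\ne d$,
\[
Q'=\frac{\kappa}{p_d}\sum_{a\neq d}\frac1{p_a}\cdot\frac{(s-p_b)(s-p_c)}{(p_a-p_b)(p_a-p_c)}
=\frac{\kappa}{p_ds}\left(1-\frac{p_dP(s)}{(p_d-s)P(0)}\right).
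\]
Hence $\Phi(p-p_d\one)=-P(0)/P(s)$ for every $d$.
A binary cubic is determined by four values, so $\Phi(z\one+yp)=-P(0)y^3/P(s)$.
Thus no monomial of weight less than $12$ occurs in the local equation.
The part of weight $12$ depends regularly on $s$ near $s=0$, and at $s=0$ it equals
\[
\frac{x^2}{P(0)^2}+\frac{xz^2}{P(0)}-y^3 .
\]
This gives \eqref{eq:E6} for general parameters, and hence the type of the singularity.

The fixed points of $\varepsilon$ are given by $w_a=\pm\sqrt{\lambda_a}$.
As $s\to0$, at such a point we have $Q=O(|\kappa|^{-1})$, while
\[
C=w_1w_2w_3w_4\sqrt\kappa\,\Bigl(\sum_d\pm\frac{\sqrt{p_d}}{\pi_d}+o(1)\Bigr),\qquad |w_a|\asymp|\kappa|^{-1/2}.
\]
For $p=(1,2,3,5)$ none of these sums vanishes, so $G\neq0$ at all fixed points when $s$ is small.
Having no fixed point is a Zariski open condition.
\end{proof}

From now on the parameters are general.

\begin{lem}\label{lem:K3}
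The component of $V$ through the origin is birational to a K3 surface $Z$, on which $\varepsilon$ acts freely.
Each $(w_a,w_b)\colon Z\to\PP^1\times\PP^1$ is a morphism of degree two, and $w_c\notin\CC(w_a,w_b)$.
The fiber of this morphism over $(0,0)$ is a configuration $\Delta$ of $(-2)$-curves of type $E_6$, independent of $a$ and $b$.
\end{lem}
\begin{proof}
We treat $(a,b)=(1,2)$.
Eliminating $w_4$ gives a form $R(w_1,w_2,w_3)$ of degree $(2,2,2)$, and $V$ is isomorphic to $\{R=0\}$ near the origin.
By \eqref{eq:w}, $x$ is a coordinate on the curve $\{H=w_1=w_2=0\}$.
So $R(0,0,w_3)$ is a nonzero multiple of $w_3^2$.
Let $f(w_1,w_2)$ be the discriminant of $R$ with respect to $w_3$, a form of degree $(4,4)$.
Then the germ of $V$ at the origin is the double cover branched along $f=0$.
Thus this curve has an $E_6$ singularity at $(0,0)$, with tangent cone $(w_1-w_2)^3$.

Regard $f$ as a binary quartic in $w_2$, and let $J(w_1)$ be its cubic invariant, a form of degree $12$.
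At $w_1=0$ the quartic has one triple root and one simple root.
Over $\CC[[w_1]]$ we move the simple root to infinity and write $f$, up to a unit, as $v^3+A_1v+B_1$.
The $E_6$ singularity forces $\ord A_1\ge3$ and $\ord B_1=4$.
Hence $\ord_0J=4$, and the discriminant of the quartic is not identically zero.
Applying $\varepsilon$ gives $\ord_\infty J=4$.
Therefore $J$ has no zero of order $6$ or more.

It follows that the curve $f=0$ is reduced and has only simple singularities.
Indeed, it has no multiple horizontal component.
If it had a multiple vertical component or a non-simple singularity, then $f$ would lie in one of the ideals
\[
(t^2),\qquad (t,v)^4,\qquad (t^2,v)^3,\qquad (t,v^2)^3,
\]
where $t$ is a local coordinate on the base and $v$ is a suitable affine coordinate on the fibers (see \cite[II.8]{BHPV}).
The invariant $J$ has degree $3$ and weight $6$ in the coefficients of the powers of $v$.
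In each case it would be divisible by $t^6$.

So the minimal resolution $Z$ of the double cover is a K3 surface.
Since $f$ is not a square, $R$ is irreducible over $\CC(w_1,w_2)$, and the generic fiber of $V\to\PP^1\times\PP^1$ consists of two conjugate points.
Hence the component of $V$ through the origin is the only one dominating $\PP^1\times\PP^1$.
It is preserved by $\varepsilon$ and is birational to $Z$.

The same argument applies to every pair $(a,b)$, and gives the same $Z$ by the uniqueness of minimal models.
Thus $Z\to V$ is an $\varepsilon$-equivariant morphism, so $\varepsilon$ acts freely on $Z$.
The configuration $\Delta$ is the preimage of the origin of $V$.
\end{proof}

Let $S=Z/\varepsilon$ be the resulting Enriques surface.
The configuration $\varepsilon\Delta$ lies over $(\infty,\infty)$, so it is disjoint from $\Delta$.
The fiber classes $F_a$ of the functions $w_a$ span a copy of $M_4$ in $\NS(Z)$.
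Let $j_{ab}$ be the covering involution of $(w_a,w_b)$.
It is anti-symplectic, preserves $\Delta$, and commutes with $\varepsilon$, because $\varepsilon$ preserves the field $\CC(w_a,w_b)$.

\begin{lem}\label{lem:j}
The morphism $(w_a,w_b)$ contracts only the curves in $\Delta\cup\varepsilon\Delta$.
The involution $j_{ab}$ preserves $M_4$ and acts on it as $\iota_{\{F_a,F_b\}}$.
\end{lem}
\begin{proof}
The invariant lattice $\NS(Z)^\varepsilon$ has rank $10$, its products are even, and its squares are divisible by $4$.
So $M_4\otimes\QQ$ is the orthogonal complement of $\Delta\cup\varepsilon\Delta$ in $\NS(Z)^\varepsilon\otimes\QQ$.

Suppose that $E$ is another contracted curve.
It is a $(-2)$-curve disjoint from $\Delta\cup\varepsilon\Delta$, and $E\ne\varepsilon E$ since $\varepsilon$ acts freely.
The class $v=E+\varepsilon E$ lies in $M_4\otimes\QQ$ and is orthogonal to $F_a$ and $F_b$.
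Its square $-4+2E\cdot\varepsilon E$ is negative and divisible by $4$, so it equals $-4$.
Write $v\cdot F_c=2m$ and $v\cdot F_d=2n$ with integers $m,n\ge0$.
Then $v^2=-\frac43(m^2-mn+n^2)$, which gives $\{m,n\}=\{1,2\}$.
After exchanging $c$ and $d$ if necessary, $v=F_a+F_b-F_c$.
The complete linear system $|F_a+F_b|$ is pulled back from $\PP^1\times\PP^1$, and it contains $|F_c|+E+\varepsilon E$.
Thus $w_c\in\CC(w_a,w_b)$, a contradiction.

The class $u=F_c-F_a-F_b$ is now orthogonal to $F_a$, $F_b$ and all contracted curves.
These classes span a nondegenerate subspace which contains $u+j_{ab*}u$.
Hence $j_{ab*}u=-u$.
\end{proof}

\subsection{The action on the exceptional curves}\label{ss:action}

Let $C_+$ and $C_-$ be the ends of the two long arms of $\Delta$, and let $C_\pm^\circ\cong\CC$ be the complement in $C_\pm$ of the other components.
Let $\widetilde G\subset\Aut(Z)$ be generated by the six involutions $j_{ab}$, and let $\widetilde G^+$ be the subgroup of words of even length.

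\begin{prop}\label{prop:action}
There are affine coordinates $\mu$ on $C_+^\circ$ and $C_-^\circ$ such that each $j_{ab}$ exchanges these two curves and is given, in both directions, by
\[
\mu\longmapsto 2\theta_a\theta_b-\mu .
\]
The group $\widetilde G^+$ fixes the other four components of $\Delta$ pointwise.
\end{prop}
\begin{proof}
Blow up the singular point twice, and use the chart $x=z^2u$, $y=z^2v$.
By \eqref{eq:E6}, the surface is given there by $A(u-\alpha_+)(u-\alpha_-)+z(\cdots)=0$.
It is smooth along $z=0$, and $C_\pm^\circ=\{z=0,\ u=\alpha_\pm\}$, with coordinate $v_\pm=v$.
By \eqref{eq:w}, we have $w_a=z+z^2(p_av+\theta_au+e_a)+O(z^3)$ for constants $e_a$.
The $j_{ab}$-invariant function $(w_a-w_b)/w_a^2$ therefore restricts on $C_\pm^\circ$ to
\[
(p_a-p_b)v_\pm+(\theta_a-\theta_b)\alpha_\pm+e_a-e_b .
\]
This function and $w_a$ are local coordinates along $C_+^\circ$.
If $j_{ab}$ preserved $C_+$, it would be the identity.
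So it exchanges $C_+$ and $C_-$, and corresponding points satisfy $v_-=v_+-\theta_a\theta_b(\alpha_+-\alpha_-)$.
Put $\mu=\pm2v_\pm/(\alpha_+-\alpha_-)$ on $C_\pm^\circ$. This gives the formula.

On the central curve of $\Delta$, the involution $j_{ab}$ is nontrivial and fixes the point on the short arm.
As $j_{ab}$ is anti-symplectic, its derivative along the short arm at this point is $1$, so it fixes the short arm pointwise.
An element of $\widetilde G^+$ fixes three points of the central curve, hence all of it.
Being symplectic, it has derivative $1$ along the two adjacent curves on the long arms.
Each of them has a second fixed point, so it is fixed pointwise.
\end{proof}

Thus $\widetilde G^+$ acts on $C_\pm^\circ$ by translations, and we obtain a homomorphism $c\colon\widetilde G^+\to\CC$.

\subsection{The blow-ups}

\begin{lem}\label{lem:Picard}
The rational parameters $(p,s)$ for which $\rho(Z)=16$ are Zariski dense.
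\end{lem}
\begin{proof}
The classes $F_a$ and the curves in $\Delta\cup\varepsilon\Delta$ show that $\rho(Z)\ge16$.
On a given K3 surface there are only countably many choices for the data $(F_a,\Delta,C_+,\varepsilon)$.
These data determine the parameters, as follows.
They determine the $j_{ab}$, and hence $p$, because
\[
c(j_{ac}j_{ad})/c(j_{bc}j_{bd})=p_b/p_a .
\]
They determine the $w_a$ up to a common scalar, since $w_a/w_b=1$ on $C_+$.
Hence they determine $\lambda_1/\lambda_2=(p_2-s)/(p_1-s)$, and so $s$.
The family therefore has four moduli.
By the Torelli theorem, its very general member has $\rho=16$.

We conclude by the specialization argument of Terasoma and Andr\'e \cite{Ter,And}.
The surfaces form a smooth projective family over a Zariski open set $U\subset\mathbb A^4_\QQ$.
By \cite[\S10.6]{Ser}, for all $u\in U(\QQ)$ outside a thin set, the absolute Galois group of $\QQ$ at $u$ and the group $\pi_1(U)$ have the same image in the automorphism group of $H^2(Z,\QQ_\ell(1))$.
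For such $u$, every divisor class on $Z_u$ has a finite monodromy orbit.
By Deligne's theorem of the fixed part, it remains algebraic on every fiber.
Thus $\rho(Z_u)=16$, and the complement of a thin set is Zariski dense.
\end{proof}

The six functions $\theta_a\theta_b$ are linearly independent.
So we can fix general rational parameters such that $\rho(Z)=16$ and no member of $\F$ vanishes on $(\theta_a\theta_b)_{a<b}$.
On each component of $\Delta$, choose a point lying on no other $(-2)$-curve of $Z$.
Let $X_Z$ be the blow-up of $Z$ at these six points and their images under $\varepsilon$.
Let $X_S$ be the blow-up of $S$ at the six corresponding points.

\begin{thm}\label{thm:K3}
For $X=X_Z$ and $X=X_S$, the group $\Aut(X)$ acts with finite kernel on the hyperbolic $3$-space of $M_4$, as a virtual fiber group.
It is finitely generated, virtually free and geometrically infinite.
\end{thm}
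\begin{proof}
Let $G_\Delta\subset\Aut(Z)$ be the stabilizer of $\Delta\cup\varepsilon\Delta$.
Since $\rho(Z)=16$, it preserves $M_4\otimes\QQ$.
Its action there is discrete, and has finite kernel because its action on $\NS(Z)$ has finite kernel.
By Lemma \ref{lem:j}, the image of $\widetilde G$ is the lattice $\widetilde\Gamma$.
Hence $\widetilde G^+$ has finite index in $G_\Delta$.

The group $\Aut(X_Z)$ is the stabilizer in $\Aut(Z)$ of the set of twelve points.
By the choice of the points, it lies in $G_\Delta$.
By Proposition \ref{prop:action}, its intersection with $\widetilde G^+$ is $\ker c$.
So $\ker c$ has finite index in $\Aut(X_Z)$.
The group $\Aut(X_S)$ is the quotient by $\langle\varepsilon\rangle$ of the centralizer of $\varepsilon$ in $\Aut(X_Z)$, so it also contains $\ker c$ with finite index.

Proposition \ref{prop:action} gives an action of $\widetilde G$ on $\RR$ by isometries, in which $j_{ab}$ is the reflection with center $\theta_a\theta_b$.
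These centers are distinct, so the image has no nontrivial finite normal subgroup.
Hence the action factors through $\widetilde\Gamma$, and $c$ factors through a subgroup $\Gamma\subset\widetilde\Gamma$ of index two.
Each $\iota_\gamma$ acts as a reflection by \eqref{eq:rec}. Let $\beta(\gamma)$ be its center.
Then $\beta$ is a height function, and $\beta(g\gamma)=\beta(\gamma)+c(g)$ for $g\in\Gamma$.
By Lemma \ref{lem:forms}, every tetrahedron is generic.
By Proposition \ref{prop:Sigma}, $c\ne0$ and $\pm c\in\Sigma^1(\Gamma)$.

Since $c(\Gamma)\subset\QQ$ is finitely generated, it is infinite cyclic.
Theorem \ref{thm:BNS} shows that $\ker c$ is finitely generated.
The assertion follows from Stallings' theorem and Lemma \ref{lem:infinite}.
\end{proof}

\section{Rational surfaces}\label{sec:rat}

\subsection{Ten points on a nodal cubic}

Let $Y$ be the blow-up of $\PP^2$ at ten distinct smooth points of an irreducible nodal cubic.
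Let $h,E_1,\dots,E_{10}$ be the standard basis of $\Pic(Y)$, and let $D$ be the strict transform of the cubic.
Then $D^2=-1$, and $D$ is the only member of $|-K_Y|$.
We have $\Pic(Y)=L\oplus\ZZ K_Y$, where $L=K_Y^\perp$ is the even unimodular lattice of signature $(1,9)$.
The group $\mathrm O^+(L)$ is generated by the reflections in $E_i-E_{i+1}$ and $h-E_1-E_2-E_3$ \cite{Vin}.
We let it act on $\Pic(Y)$ by fixing $K_Y$.

Choose a coordinate $t$ on the normalization of $D$ such that the node corresponds to $t=0,\infty$, and the degree-one line bundle $K_Y|_D$ is given by the point $t=1$.
Define $\psi\colon\Pic(Y)\to\CC^*$ by sending a class whose restriction to $D$ is $\sum n_ja_j$ to $\prod t(a_j)^{n_j}$.
Then $\psi(K_Y)=1$, and $\varphi=\psi|_L$ is the period.

We assume throughout that $\varphi(\alpha)\ne1$ for every root $\alpha\in L$.
Every homomorphism $\varphi\colon L\to\CC^*$ with this property occurs: embed $D$ by the line bundle of degree three given by $\psi(h)$, and blow up the points $t=\psi(E_i)$.
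Let $\Aut_D(Y)$ be the group of automorphisms fixing $D$ pointwise.
The following is a standard case of the Torelli theorem \cite{Loo,McM}.

\begin{lem}\label{lem:Torelli}
For $w\in\mathrm O^+(L)$, the classes $wE_i$ are represented by disjoint $(-1)$-curves, whose contraction is a morphism to $\PP^2$ given by $wh$.
The map $g\mapsto g_*$ identifies $\Aut_D(Y)$ with $\{w\in\mathrm O^+(L)\mid\varphi\circ w=\varphi\}$.
This group is torsion-free.
\end{lem}
\begin{proof}
In any such plane model, no three of the ten points are collinear, since $\varphi(\alpha)\neq1$ for all roots.
So a quadratic transformation based at three of them gives another such model, and the first assertion follows by induction on the word length of $w$.
The plane model attached to $w$, together with the parametrization of the cubic, is determined by $\psi\circ w$.
This gives the second assertion.
Finally, an element of $\Aut_D(Y)$ has trivial differential at the node, so it is the identity if it has finite order.
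\end{proof}

\subsection{The wall-crossing formula}\label{ss:formula}

Let $I$ be the ideal sheaf of $D$.
Choose local coordinates $x,y$ at the node such that $D=\{xy=0\}$, with $x=t$ on one branch and $y=1/t$ on the other.
Adjunction identifies $I/I^2$ with $K_Y|_D$, by $\xi\mapsto\xi\wedge dt/t$.
The space of sections is one-dimensional.
Let $\sigma$ be the section for which $\sigma\wedge dt/t=dx\wedge dy$ at the node. Its only zero is $t=1$.
For a function $F$ defined near a point of $D$, write $\dot F=t\,d(F|_D)/dt$.

\begin{lem}\label{lem:c}
Every $g\in\Aut_D(Y)$ acts trivially on $I/I^2$.
There is a homomorphism $c\colon\Aut_D(Y)\to\CC$ such that $g^*F-F\equiv c(g)\dot F\sigma\pmod{I^2}$ for every local function $F$.
\end{lem}
\begin{proof}
The action on $I/I^2$ is multiplication by a regular function on $D$.
This function is constant, and it equals $1$ at the node.
Hence $F\mapsto g^*F-F$ induces a derivation $\mathcal O_D\to I/I^2$, which is additive in $g$.
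On the smooth locus it has the form $F\mapsto\dot F\xi$ for a section $\xi$ of $I/I^2$.

At the node, $g^*x-x$ and $g^*y-y$ lie in $I$, and $g^*(xy)\equiv xy\pmod{I^2}$.
It follows that $g^*x=x(1+xy\,a)$ and $g^*y=y(1+xy\,b)$ for local functions $a,b$.
So $\xi=a\cdot xy$ on one branch and $\xi=-b\cdot xy$ on the other.
The rational $2$-form with divisor $-D$ and residue $dt/t$ is $g$-invariant.
Comparing its terms of order $xy$ gives $a(0)+b(0)=0$.
Thus $\xi$ extends over the node, and is a multiple of $\sigma$.
\end{proof}

For any homomorphism $\varphi\colon L\to\CC^*$, and for classes $v,v'$ whose projections to $L\otimes\RR$ lie in the positive cone, put
\[
\Theta_\varphi(v,v')=\frac12\sum_{\alpha\in L,\ \alpha^2=-2}\bigl(\sgn(\alpha\cdot v)-\sgn(\alpha\cdot v')\bigr)\varphi(\alpha).
\]
The sum is finite, since a compact segment meets only finitely many root hyperplanes.
For $w\in\mathrm O^+(L)$ we have
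\begin{equation}\label{eq:Theta}
\begin{gathered}
\Theta_\varphi(v,v')+\Theta_\varphi(v',v'')=\Theta_\varphi(v,v''),\\
\Theta_\varphi(wv,wv')=\Theta_{\varphi\circ w}(v,v'),\qquad \Theta_{1/\varphi}=-\Theta_\varphi .
\end{gathered}
\end{equation}

\begin{thm}\label{thm:formula}
For every $g\in\Aut_D(Y)$ and every $v$ as above, $c(g)=\Theta_\varphi(v,g_*v)$.
\end{thm}
\begin{proof}
Let $F_1,F_2$ be rational functions on $Y$ with nonconstant restrictions to $D$.
Along $D$, the form $dF_1/\dot F_1-dF_2/\dot F_2$ is conormal. So
\[
\delta(F_1,F_2)=\frac1\sigma\left(\frac{dF_1}{\dot F_1}-\frac{dF_2}{\dot F_2}\right)
=\frac{dF_1\wedge dF_2}{\dot F_1\dot F_2\;\sigma\wedge dt/t}
\]
is a rational function of $t$.
It satisfies $\delta(F_1,F_2)+\delta(F_2,F_3)=\delta(F_1,F_3)$, and it is unchanged by M\"obius transformations of $F_1$ or $F_2$.
By Lemma \ref{lem:c}, $\delta(g^*F,F)=c(g)$.

Each class in the $\mathrm O^+(L)$-orbit of $h-E_1$ defines a conic bundle $Y\to\PP^1$.
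For two such classes $f_1,f_2$, with conic bundles $F_1,F_2$, let $\delta_0(f_1,f_2)$ be the constant term of the Laurent expansion of $\delta(F_1,F_2)$ at $t=0$.
Define
\[
B(f)=\psi(f)+\frac12\sum_{\alpha\cdot f=0}\psi(\alpha)-\sum_{e}\psi(e),
\]
where $\alpha$ runs over the roots of $L$ orthogonal to $f$, and $e$ runs over the eighteen components of the singular fibers.
We claim that
\begin{equation}\label{eq:claim}
\delta_0(f_1,f_2)=\Theta_\varphi(f_1,f_2)+B(f_2)-B(f_1).
\end{equation}
Both sides are additive along chains.
Each generating reflection fixes $h-E_1$ or sends it to $h-E_2$.
So we may assume that $(f_1,f_2)=(w(h-E_1),w(h-E_2))$ for some $w$.
Then $(F_1,F_2)\colon Y\to\PP^1\times\PP^1$ contracts nine disjoint $(-1)$-curves $e_1,\dots,e_9$.

Put $\psi_k=\psi(f_k)$ and $t_i=\psi(e_i)$.
The function $F_k|_D$ has degree two and takes the same value at $0$ and $\infty$.
So we may assume that $F_k|_D=t/(t^2+\psi_k)$. Then
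\[
\dot F_k=\frac t{\psi_k}\cdot\frac{1-t^2/\psi_k}{(1+t^2/\psi_k)^2},\qquad\text{and}\qquad dF_k=\frac{dx}{\psi_k}+dy\ \text{ at the node}.
\]
The divisor of $dF_1\wedge dF_2$ is $\sum e_i-2F_1^{-1}(\infty)-2F_2^{-1}(\infty)$.
Its divisor and its value at the node give
\[
\frac{dF_1\wedge dF_2}{\sigma\wedge dt/t}=\left(\frac1{\psi_1}-\frac1{\psi_2}\right)\frac{\prod_i(1-t/t_i)}{(1-t)(1+t^2/\psi_1)^2(1+t^2/\psi_2)^2}.
\]
Therefore
\[
\delta(F_1,F_2)=\frac{\psi_2-\psi_1}{t^2}\cdot\frac{\prod_i(1-t/t_i)}{(1-t)(1-t^2/\psi_1)(1-t^2/\psi_2)},
\]
and
\begin{equation}\label{eq:delta0}
\delta_0(f_1,f_2)=(\psi_2-\psi_1)\Bigl(\sum_{i<j}\frac1{t_it_j}-\sum_i\frac1{t_i}+1\Bigr)+\frac{\psi_2}{\psi_1}-\frac{\psi_1}{\psi_2}.
\end{equation}

We now compute the right-hand side of \eqref{eq:claim}.
Put $\alpha^k_{ij}=f_k-e_i-e_j$.
The roots orthogonal to $f_k$ are $\pm(e_i-e_j)$ and $\pm\alpha^k_{ij}$, and the fiber components are $e_i$ and $f_k-e_i$.
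Writing a root in the basis $f_1,f_2,e_i$ shows that it has different signs on $f_1$ and $f_2$ exactly when it is $\pm(f_2-f_1)$ or $\pm\alpha^k_{ij}$. Hence
\begin{align*}
\Theta_\varphi(f_1,f_2)&=\frac{\psi_2}{\psi_1}-\frac{\psi_1}{\psi_2}
+\frac12\sum_{i<j}\bigl(\psi(\alpha^2_{ij})-\psi(-\alpha^2_{ij})-\psi(\alpha^1_{ij})+\psi(-\alpha^1_{ij})\bigr),\\
B(f_2)-B(f_1)&=(\psi_2-\psi_1)\Bigl(1-\sum_i\frac1{t_i}\Bigr)\\
&\qquad+\frac12\sum_{i<j}\bigl(\psi(\alpha^2_{ij})+\psi(-\alpha^2_{ij})-\psi(\alpha^1_{ij})-\psi(-\alpha^1_{ij})\bigr).
\end{align*}
Their sum is \eqref{eq:delta0}, which proves \eqref{eq:claim}.

Since $g$ preserves $\psi$, we have $B(g^*f)=B(f)$. Thus
\[
c(g)=\delta_0(g^*f,f)=\Theta_\varphi(g^*f,f)=\Theta_\varphi(f,g_*f).
\]
By \eqref{eq:Theta}, the last expression is unchanged when $f$ is replaced by $v$.
\end{proof}

\subsection{Two more blow-ups}

Suppose that $M=\ker\varphi$ is a nondegenerate sublattice of $L$.
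Choose a smooth point $o\in D$ such that no positive power of $t(o)$ lies in $\varphi(L)$.
Blow up $o$, and let $A\cong\PP^1$ be the exceptional curve.
Denote by $\infty\in A$ its intersection with the strict transform of $D$.
For $q\in A$, let $X_q$ be the further blow-up at $q$.
It has Picard number $13$.
Since $\sigma(o)\ne0$, Lemma \ref{lem:c} shows that $g\in\Aut_D(Y)$ acts on $A\setminus\{\infty\}\cong\CC$ by the translation $c(g)$, in a suitable coordinate.

We must exclude automorphisms of $X_q$ that do not come from $Y$.
We do this by specializing to an anticanonical surface, as in \cite{Hir}.

\begin{prop}\label{prop:rigid}
For all but countably many $q\in A$, we have $\Aut(X_q)=\ker c$.
\end{prop}
\begin{proof}
The $X_q$ form a smooth projective family over $A$, and we identify their Picard groups.
Let $E_{11},E_{12}$ be the total exceptional classes, and let $A'=E_{11}-E_{12}$ be the strict transform of $A$, a $(-2)$-curve on every $X_q$.
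Write $K$ for the canonical class.

The relative automorphism scheme has countably many components.
Take $q\neq\infty$ outside the images of those that do not dominate $A$.
Let $g\in\Aut(X_q)$ and $w=g_*$.
Then $w$ is induced by an automorphism of $X_{q'}$ for all but finitely many $q'$.

On $X_\infty$, the strict transform $D'$ of $D$ is anticanonical, with $D'^2=-3$.
By the choice of $o$, the kernel of $\Pic(X_\infty)\to\Pic(D')$ is $N=M\oplus\ZZ A'$.
By adjunction, every negative curve on $X_\infty$ other than $D'$ is a $(-1)$-curve or a $(-2)$-curve disjoint from $D'$.
A $(-2)$-curve $C\neq A'$ would have class $v+kA'$ with $v\in M$.
The inequalities $C\cdot A'=-2k\ge0$ and $C\cdot E_{12}=k\ge0$ would make $v$ a root of $M$, which is excluded.
So $A'$ is the only $(-2)$-curve.

\emph{Step 1: $w$ preserves the ample cone of $X_\infty$.}
Let $H$ be ample on $X_\infty$.
Then $H$, and hence $wH$, is ample on a general $X_{q'}$.
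We have $wH\cdot D'=H\cdot D'>0$.
Any other curve $C$ on $X_\infty$ is $A'$, or satisfies $C^2\ge-1$ and $K\cdot C\le0$.
In both cases its class is effective on $X_{q'}$; in the second case this follows from Riemann--Roch.
So $wH\cdot C>0$, and $wH$ is ample by Nakai's criterion.
The same holds for $w^{-1}$.
Consequently $w$ permutes the classes of negative curves on $X_\infty$, which are primitive and span the extremal rays of negative square.
In particular $wA'=A'$.

\emph{Step 2: $w$ is induced by an automorphism of $X_\infty$.}
By Step 1, the curves with classes $wE_{12},wA',wE_{10},\dots,wE_1$ can be contracted successively to give $\PP^2$.
The classes $w(h-E_i-E_j)$ with $i<j\le4$ are irreducible curves, so the first four points of this model are in general position.
The contractions extend to the nearby fibers, by the stability of $(-1)$-curves.

Let $\mathcal B$ be the projective variety parametrizing sequences of eight blow-ups of the marked quintic del Pezzo surface.
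The original marking and its image under $w$ give two holomorphic maps from a neighborhood of $\infty\in A$ to $\mathcal B$.
They agree away from $\infty$, so they agree at $\infty$.

\emph{Step 3: $wE_{12}=E_{12}$.}
An automorphism of $X_\infty$ preserves $D'$ and acts on $\Pic^0(D')\cong\CC^*$ by a sign $\epsilon=\pm1$.
So $w$ preserves $N$ and acts on $K^\perp/N$ by $\epsilon$.
As $N$ is nondegenerate, $w$ acts by $\epsilon$ on the orthogonal complement of $N$ in $K^\perp\otimes\QQ$.
This complement contains $\zeta-\frac23K$, where $\zeta=E_{11}+E_{12}$.
If $\epsilon=-1$, then $w\zeta=\frac43K-\zeta$, which is not integral.
So $w\zeta=\zeta$, and together with $wA'=A'$ this gives $wE_{12}=E_{12}$.

Hence $g$ descends to an automorphism of $Y$ fixing $o$.
It preserves $D$ and the point $t=1$, so it acts on $D$ by $t\mapsto t^{\pm1}$.
Since $t(o)\neq\pm1$, it lies in $\Aut_D(Y)$.
It fixes $q$, so $c(g)=0$.
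Conversely, every element of $\ker c$ lifts to $X_q$.
\end{proof}

\subsection{Height functions from periods}

We embed $M_5$ in $L$.
Let $\be_a$ be the standard basis of $\ZZ^5$ and $\one=\sum\be_a$.
For $n\in\ZZ^5$ write $\bar n=\sum n_a$, and put $D_5=\{d\in\ZZ^5\mid\bar d\text{ is even}\}$.
Consider the group
\[
\Bigl\{(n,y)\in\ZZ^5\times\tfrac12\ZZ^5\Bigm| y-n-\tfrac{\bar n}2\one\in2D_5\Bigr\},\qquad
(n,y)^2=\frac{\bar n^2}8-\frac12\sum n_a^2-\frac12\sum y_a^2 .
\]
Substituting $y=n+\frac{\bar n}2\one+2d$ gives
\[
(n,y)^2=-\bar n^2-\sum n_a^2-2\sum d_a^2-2\sum n_ad_a-\bar n\bar d,
\]
which is even.
The signature is $(1,9)$.
The form in $n$ has determinant $1/128$ on $\ZZ^5$, and the form in $y$ has determinant $-128$ on $2D_5$.
So this lattice is unimodular, and we identify it with $L$.

The vectors $F_a=(2\one-2\be_a,0)$ satisfy $(n,y)\cdot F_a=n_a$.
They span a copy of $M_5$, of determinant $128$.
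It is therefore the whole orthogonal complement $\{y=0\}$ of $\{n=0\}$, and is primitive.

Every element of $W_5$ extends to $L$.
This is clear for permutations.
The reflection in $F_1+F_2+F_3-F_4-F_5$ extends as
\[
(n,y)\longmapsto\bigl(n+m(\be_4+\be_5),\ (-y_1,-y_2,-y_3,y_4,y_5)\bigr),\qquad m=\bar n-2n_4-2n_5 .
\]
Indeed, this map changes $z=y-n-\frac{\bar n}2\one$ by $-2(z_i+n_i+n_1+n_2+n_3)$ in the coordinates $i\le3$ and by $-2m$ in the other two, hence by an element of $2D_5$.

For $r\in\{4,5\}$, put
\[
T_r=\Hom(L/M_r,\CC^*),\qquad \Gamma_r=\{w\in\mathrm O^+(L)\mid w\text{ acts trivially on }L/M_r\}.
\]
Then $T_5\subset T_4$ are algebraic tori.
The group $\Gamma_r$ acts trivially on $M_r^\perp$, and restriction identifies it with the finite-index subgroup of $\mathrm O^+(M_r)$ acting trivially on the discriminant group.
So $\Gamma_r'=\Gamma_r\cap W_r$ has finite index in both $\Gamma_r$ and $W_r$.

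Put $k=F_1+\dots+F_5$. For $\varphi\in T_r$, $g\in\Gamma_r$ and an edge $\{F,F'\}$ of $\K_r$, define
\[
c_\varphi(g)=\Theta_\varphi(k,gk),\qquad \beta_\varphi(\{F,F'\})=\Theta_\varphi(k,F+F').
\]
By \eqref{eq:Theta}, $c_\varphi$ is a homomorphism, and $\beta_\varphi(g\gamma)=\beta_\varphi(\gamma)+c_\varphi(g)$ for $g\in\Gamma_r'$.
Formula \eqref{eq:iota} defines an isometry of $L$ which is $-1$ on $L/M_r$.
So $\varphi\circ\iota_\gamma=1/\varphi$, and \eqref{eq:Theta} shows that $\beta_\varphi$ satisfies \eqref{eq:height}.
In particular, $\beta_\varphi$ is a height function when $\varphi$ is real.

\begin{lem}\label{lem:indep}
Let $f$ be a nonzero function of sum zero on the edges of a maximal simplex of $\K_5$.
Then the regular function $\varphi\mapsto\sum_\gamma f(\gamma)\beta_\varphi(\gamma)$ on $T_5$ is not identically zero.
\end{lem}
\begin{proof}
Since $f$ has sum zero, the base point $k$ plays no role.
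By \eqref{eq:Theta}, and because elements of $W_5$ extend to $L$, we may assume that the simplex is $\{F_1,\dots,F_5\}$.
We have
\[
\beta_\varphi(\{F_i,F_j\})=\frac12\sum_{\alpha=(n,y)}\bigl(\sgn\bar n-\sgn(n_i+n_j)\bigr)\varphi(\alpha).
\]
We compute the coefficient of the character of $T_5$ given by the root $\alpha_{ab}=(\be_a+\be_b,\one-\be_a-\be_b)$.
A root $(n,y)$ congruent to $\alpha_{ab}$ modulo $M_5$ satisfies
\[
n\equiv\be_a+\be_b\pmod2,\qquad \bar n\equiv2\pmod 8,\qquad \sum_l n_l^2=\frac{\bar n^2}4+1 .
\]
From $\sum_l n_l^2\ge n_i^2+(\bar n-n_i)^2/4$ we get $5n_i^2-2\bar nn_i\le4$, so $\bar nn_i\ge0$ for every $i$.
Hence the root contributes only if $n_i=n_j=0$.
In that case $\{i,j\}$ is disjoint from $\{a,b\}$ by parity, and $\bar n^2/3\le\bar n^2/4+1$.
This forces $\bar n=2$ and $n=\be_a+\be_b$.

So the coefficient is $\frac12$ if $\{i,j\}$ and $\{a,b\}$ are disjoint, and $0$ otherwise.
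The matrix of these coefficients is half the adjacency matrix of the Petersen graph.
The eigenvalues of that adjacency matrix are $3$, $1$ and $-2$, so it is invertible.
\end{proof}

\subsection{The examples}

If $\varphi\in T_r$ is injective on $L/M_r$, then $\ker\varphi=M_r$ is nondegenerate and has no roots.
Lemma \ref{lem:Torelli} gives $\Aut_D(Y)=\Gamma_r$, and Theorem \ref{thm:formula} gives $c=c_\varphi$.
By Proposition \ref{prop:rigid}, we obtain a rational surface $X(\varphi)$ of Picard number $13$ with
\begin{equation}\label{eq:Aut}
\Aut(X(\varphi))=\ker(c_\varphi\colon\Gamma_r\to\CC).
\end{equation}
This group is torsion-free, and acts trivially on the orthogonal complement of $M_r$ in the Picard group.
Note that the points of $T_r$ whose coordinates are distinct primes are injective on $L/M_r$.
They are Zariski dense, even if finitely many primes are excluded.

\begin{thm}\label{thm:rat3}
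There is $\varphi\in T_4$ such that $\Aut(X(\varphi))$ is a free group of finite rank, acting on the hyperbolic $3$-space of $M_4$ as a virtual fiber group.
In particular, it is geometrically infinite.
\end{thm}
\begin{proof}
Evaluate the members of $\F$ on the values of $\beta_\varphi$ at the edges of $\{F_1,\dots,F_4\}$.
By Lemma \ref{lem:indep}, we get nonzero regular functions on $T_4$.
Choose $\varphi\in T_4(\QQ)$, injective on $L/M_4$, at which none of them vanishes.
Then every tetrahedron is generic for $\beta_\varphi$.
By Proposition \ref{prop:Sigma}, $\pm c_\varphi\in\Sigma^1(\Gamma_4')$.
The image of $c_\varphi$ lies in $\QQ$, so it is infinite cyclic.

By Theorem \ref{thm:BNS} and Stallings' theorem, \eqref{eq:Aut} is a finitely generated virtual fiber group.
Being torsion-free and virtually free, it is free.
Lemma \ref{lem:infinite} gives the last assertion.
\end{proof}

To remove the parabolic elements, we take periods in a cubic field.

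\begin{thm}\label{thm:rat4}
There is $\varphi\in T_5$ such that $\Aut(X(\varphi))$ is finitely generated, all its nontrivial elements are loxodromic, and its limit set is the boundary of the hyperbolic $4$-space of $M_5$.
This group is geometrically infinite, and hence not convex cocompact.
\end{thm}
\begin{proof}
Choose representatives of the $\Gamma_5'$-orbits of maximal simplices.
On each of them consider the following linear forms in the ten heights: the members of $\F$ applied to its five tetrahedra, and the differences of the heights of two adjacent edges.
Evaluated on $\beta_\varphi$, they give a finite set $\mathcal Q$ of regular functions on $T_5$.
By Lemma \ref{lem:indep}, linearly independent forms on one simplex give linearly independent functions.
The condition
\begin{equation}\label{eq:det}
\det\bigl(q_i(\varphi_j)\bigr)_{i,j}\neq0\quad\text{for all linearly independent }q_1,q_2,q_3\in\mathcal Q
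\end{equation}
defines a nonempty Zariski open set of triples $(\varphi_1,\varphi_2,\varphi_3)\in T_5^3$.

Let $E$ be a totally real cubic field.
By weak approximation, there is $\varphi\in T_5(E)$ whose three real conjugates $\varphi_1=\varphi$, $\varphi_2$, $\varphi_3$ satisfy \eqref{eq:det}.
Multiply $\varphi$ by a suitable point whose coordinates are distinct primes, chosen so that the coordinates of $\varphi$ are units at these primes.
We may then assume also that $\varphi$ is injective on $L/M_5$.
The homomorphism $c_\varphi$ takes values in $E$, and the $c_{\varphi_j}$ are its conjugates.

Let $\chi\colon\Gamma_5'\to\RR$ be a nonzero homomorphism vanishing on $\ker c_\varphi$.
Then $\chi=\sum\nu_jc_{\varphi_j}$ for a nonzero vector $\nu\in\RR^3$, and $\beta=\sum\nu_j\beta_{\varphi_j}$ is a height function for $\chi$.
Suppose that some maximal simplex contains no generic tetrahedron. We may take it among the representatives.
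By Lemma \ref{lem:forms}, on each of its five tetrahedra some member of $\F$ vanishes on $\beta$.
By Lemma \ref{lem:five}, three of these five forms are linearly independent.
This contradicts \eqref{eq:det}.
Hence $\chi\in\Sigma^1(\Gamma_5')$ by Proposition \ref{prop:Sigma}.
By Theorem \ref{thm:BNS}, the group \eqref{eq:Aut} is finitely generated.

Next we show that it has no parabolic elements.
By Lemma \ref{lem:W}(i), every parabolic fixed point of $\Gamma_5$ is a vertex $F$ of $\K_5$.
Let $\gamma_0,\dots,\gamma_3$ be the edges at $F$ in a maximal simplex.
The elements $g_i=\iota_{\gamma_0}\iota_{\gamma_i}$ $(i=1,2,3)$ lie in $\Gamma_5'$ and act on the horospheres at $F$ by translations.
By \eqref{eq:height},
\[
c_{\varphi_j}(g_i)=2\bigl(\beta_{\varphi_j}(\gamma_0)-\beta_{\varphi_j}(\gamma_i)\bigr),
\]
and this matrix is invertible by \eqref{eq:det}.
So the $g_i$ generate a free abelian group of rank three on which $c_\varphi$ is injective.
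This group has finite index in the stabilizer of $F$.
Hence $\ker c_\varphi$ contains no parabolic element.
As it is torsion-free, all its nontrivial elements are loxodromic.

Finally, $\ker c_\varphi$ is a normal subgroup of infinite index in the lattice $\Gamma_5$.
It is infinite, since it contains the commutator subgroup.
Lemma \ref{lem:infinite} completes the proof.
\end{proof}

\begin{cor}\label{cor:entropy}
For the surfaces of Theorems \ref{thm:rat3} and \ref{thm:rat4}, every positive value of the entropy is attained by infinitely many conjugacy classes of automorphisms.
\end{cor}
\begin{proof}
Let $g\in\ker c_\varphi$ be loxodromic, and choose $u\in\Gamma_r$ with $c_\varphi(u)\neq0$.
The elements $u^mgu^{-m}$ lie in $\ker c_\varphi$ and have the same entropy.
The centralizer of $g$ in $\Gamma_r$ contains $\langle g\rangle$ with finite index, so $c_\varphi$ vanishes on it.
Hence these elements are pairwise non-conjugate in $\ker c_\varphi$.
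\end{proof}

\begin{rem}
Corollary \ref{cor:entropy} shows that the finiteness of conjugacy classes used in \cite{KTT} fails for these surfaces.
We do not claim that the gap theorem itself fails for them.
We also leave open whether Theorem \ref{thm:B} has an analogue for blow-ups of K3 or Enriques surfaces, and whether a closed doubly degenerate surface group can occur in Theorem \ref{thm:A}.
\end{rem}

\end{document}
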